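\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The string hypothesis for the periodic Heisenberg chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Bethe's count of the eigenstates of the Heisenberg chain rests on the string hypothesis, which asserts that the Bethe roots group into vertical arithmetic progressions. We prove this hypothesis for the XXZ chain with anisotropy $\Delta>1$ and $N$ particles on a ring with $L$ sites. Once $L-2N$ exceeds a constant depending only on $\Delta$, all roots of every eigenstate form strings, with deviations exponentially small in $L-2N$. Each string content occurs the predicted number of times. If $L-2N\ge C\log L$, the quantum numbers of the Gaudin--Takahashi equations label the eigenstates bijectively. At $\Delta=1$, where the literal hypothesis is false, we prove it for all but $o(L)$ of the bounded roots of every eigenstate whose spin is proportional to $L$. The proof applies the maximum principle to the whole hierarchy of fused transfer matrices.
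\end{abstract}

\setlength{\parskip}{0pt}
\tableofcontents
\setlength{\parskip}{6pt}

\section{Introduction}

\subsection{Background}

The Bethe ansatz describes an eigenstate of the Heisenberg chain with $N$ particles on $L$ sites by $N$ complex numbers, its \emph{Bethe roots}. Bethe~\cite{Bethe} argued that the ansatz is complete by assuming that the roots group into \emph{strings}, which represent bound states, and counting the possible arrangements of strings. This assumption is the \emph{string hypothesis}. Takahashi~\cite{Takahashi} and Gaudin~\cite{Gaudin} built the thermodynamics of the chain on it, and Kirillov~\cite{Kirillov} developed the resulting combinatorics.

There are thus two completeness problems. The first asks whether the Bethe equations have enough solutions. It was treated for generic inhomogeneous chains by Langlands and Saint-Aubin~\cite{LSA} and by Tarasov and Varchenko~\cite{TV}, and for the homogeneous isotropic chain by Mukhin, Tarasov and Varchenko~\cite{MTV}. Brattain, Do and Saenz~\cite{BDS}, whose paper is our starting point, carried the approach of~\cite{LSA} over to the periodic asymmetric simple exclusion process (ASEP). Iwao~\cite{Iwao} has recently returned to that count.

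The second problem is Bethe's own, and asks what the solutions are. Dorlas~\cite{Dorlas}, in a remark quoted in~\cite{BDS}, singled out bound states in finite volume as the difficulty of the Heisenberg chain. On the infinite line with finitely many particles, strings are exact and complete~\cite{BT,BCPS}. On a fixed ring they appear as $\Delta\to\infty$~\cite{LSA,KN}. For fixed $\Delta$ and $N$ proportional to $L$, the rigorous results known to us on the position of the roots concern the ground state and finite excitations of it~\cite{YY,Kozlowski,DKKMT}.

Moreover, the hypothesis is not expected to hold without restriction. At $\Delta=1$ it fails for roots of size $\sqrt L$, already when $N=2$~\cite{EKS}, and strings of macroscopic length bend~\cite{Sutherland}. Near the antiferromagnetic ground state, where $L-2N$ is bounded, one finds quartets and wide pairs in place of strings~\cite{Woynarovich,BVV}. We show that for $\Delta>1$ such failures are confined to bounded values of
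\[
m=L-2N .
\]

Write $\Delta=\cosh\eta$. An \emph{$n$-string} with \emph{centre} $x\in\R$ and \emph{deviation} at most $\eps$ is a family of numbers $\lambda_1,\dots,\lambda_n\in\C/\pi\Z$ with
\[
\Big|\lambda_j-x-\frac{i\eta}{2}(n+1-2j)\Big|\le\eps\qquad\text{for } j=1,\dots,n.
\]
Our main result is the following.

\begin{maintheorem}\label{thm:strings}
For every $\Delta>1$ there are constants $m_0,c>0$ such that, for all $L$ and $N$ with $m\ge m_0$, the Bethe roots of every eigenstate of the periodic XXZ chain can be partitioned into strings of deviation at most $e^{-cm}$.
\end{maintheorem}

The constants do not depend on $L$, and there is no restriction on the energy of the state or on the lengths of the strings. After using spin reversal for $N>L/2$, the excluded sectors contain a fraction $O(L^{-1/2})$ of the $2^L$ eigenstates. At any fixed density $N/L<1/2$, the deviations are exponentially small in $L$.

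The hypothesis also predicts which arrangements of strings occur. If a state has $M_n$ strings of length $n$, we call $(M_n)_{n\ge1}$ its \emph{content}. Its \emph{vacancy numbers} are
\begin{equation}\label{eq:vacancy}
P_n=L-2\sum_{l\ge1}\min(n,l)M_l .
\end{equation}

\begin{maintheorem}\label{thm:count}
Let $\Delta>1$ and $m\ge m_0$.
\begin{enumerate}
\item[(a)] For any non-negative integers $M_n$ with $\sum_n nM_n=N$, the number of eigenstates with content $(M_n)$ is
\begin{equation}\label{eq:count}
\frac{L}{m}\prod_{n\ge1}\binom{P_n+M_n-1}{M_n}.
\end{equation}
\item[(b)] There are $C,c>0$ depending only on $\Delta$ such that, if also $m\ge C\log L$, the string centres of every eigenstate satisfy the Gaudin--Takahashi equations~\eqref{eq:GT} up to an error $e^{-cm}$. The resulting quantum numbers give a bijection from the eigenstates to the labels of Definition~\ref{def:label}.
\end{enumerate}
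\end{maintheorem}

At $\Delta=1$ the roots lie in $\C$, and strings are defined with $\eta=1$. Because of the failures mentioned above, we restrict attention to bounded roots.

\begin{maintheorem}\label{thm:xxx}
Let $\Delta=1$. For all $\eps,R>0$ there are $L_0,c>0$ with the following property. If $L\ge L_0$ and an eigenstate has $N\le(\frac12-\eps)L$ Bethe roots, then its roots contain a family of disjoint strings of deviation at most $e^{-cL}$ that covers all but $\eps L$ of the roots in the disc $|\lambda|\le R$.
\end{maintheorem}

Our tools are the eigenvalues $T_n$ of the fused transfer matrices, whose functional relations are classical~\cite{KRS,KR,KP,KLWZ}. The physics literature identifies their real zeros with holes, and uses their approximate unitarity in typical states to relate them to string densities~\cite{Volin,IMP,IQDB}. The new ingredients are a bound that makes this approximate unitarity hold in every state, uniformly in $n$ and $L$, and a recursion that converts zeros of the $T_n$ into strings of Bethe roots. The labels, their enumeration and the limit $\Delta\to\infty$ follow Kuniba and Nakanishi~\cite{KN}; see also~\cite{KTT}.

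We do not treat $|\Delta|<1$, the sectors $m<m_0$, or spin $o(L)$ at $\Delta=1$. Self-adjointness is essential to the proof, so the non-reversible ASEP generator itself is not covered either.

\subsection{The XXZ chain and the Bethe ansatz}

The periodic XXZ Hamiltonian acts on $(\C^2)^{\otimes L}$ by
\[
H=\sum_{k\in\Z/L\Z}\big(\sigma^x_k\sigma^x_{k+1}+\sigma^y_k\sigma^y_{k+1}+\Delta(\sigma^z_k\sigma^z_{k+1}-1)\big).
\]
It preserves the number $N$ of down spins, which we call particles. For $\Delta=(p+q)/(2\sqrt{pq})$, the operator $\frac12\sqrt{pq}\,H$ is the generator of the ASEP with rates $p$ and $q$, tilted by the current so as to be symmetric. For $p=q$ it is the generator of the symmetric exclusion process.

The proofs use real inhomogeneities $\xi_1,\dots,\xi_L$ and a real twist $\psi$. Theorems~\ref{thm:strings} and~\ref{thm:count} hold for all their values, and the chain above is the case $\xi_k=\psi=0$. Define the transfer matrix
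\[
\bT(u)=\operatorname{Tr}\left[\begin{pmatrix}e^{i\psi}&0\\0&e^{-i\psi}\end{pmatrix}\mathcal L_L(u-\xi_L)\cdots\mathcal L_1(u-\xi_1)\right],\qquad
\mathcal L_k(u)=2\begin{pmatrix}\sin(u+\frac{i\eta}2\sigma_k^z)&i\sinh\eta\,\sigma_k^-\\ i\sinh\eta\,\sigma_k^+&\sin(u-\frac{i\eta}2\sigma_k^z)\end{pmatrix}.
\]
The operators $\bT(u)$ commute with one another, and $H$ is obtained from their logarithmic derivative when $\xi_k=\psi=0$. For real $u$, taking the adjoint of each entry of $\mathcal L_k$ amounts to conjugating this $2\times2$ matrix by $\sigma^y$. Hence $\bT(u)$ is self-adjoint. By the \emph{eigenstates} we mean the $\binom LN$ members of an orthonormal basis of joint eigenvectors with $N$ particles.

We write $f^{[k]}(u)=f(u+ik\eta/2)$, and we put
\[
\phi(u)=\prod_{k=1}^L2\sin(u-\xi_k),\qquad Q(u)=e^{-\psi u/\eta}\prod_{j=1}^N2\sin(u-\lambda_j).
\]
The \emph{Bethe roots} of an eigenstate with eigenvalue $T(u)$ are the numbers $\lambda_j\in\C/\pi\Z$ for which Baxter's equation
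\begin{equation}\label{eq:TQ}
TQ=\phi^{[1]}Q^{[-2]}+\phi^{[-1]}Q^{[2]}
\end{equation}
holds. They exist and are unique by Proposition~\ref{prop:roots}. Setting $u=\lambda_j$ gives the \emph{Bethe equations}
\begin{equation}\label{eq:BE}
e^{2i\psi}\phi(\lambda_j+\tfrac{i\eta}2)\prod_{k\ne j}\sin(\lambda_j-\lambda_k-i\eta)=\phi(\lambda_j-\tfrac{i\eta}2)\prod_{k\ne j}\sin(\lambda_j-\lambda_k+i\eta).
\end{equation}

Multiplying~\eqref{eq:BE} along an exact string leads to equations for the centres. For $k\ge1$, let $\theta_k$ be the continuous odd function on $\R$ with
\[
\frac{\sin(x+ik\eta/2)}{\sin(x-ik\eta/2)}=-e^{-i\theta_k(x)},
\]
so that $\theta_k(x+\pi)=\theta_k(x)+2\pi$. With $\theta_0=0$, put
\[
\Theta_{nl}=\theta_{|n-l|}+2\theta_{|n-l|+2}+\dots+2\theta_{n+l-2}+\theta_{n+l}.
\]
This sum has $2\min(n,l)-\delta_{nl}$ non-zero terms, counted with multiplicity. Given real centres $x_{n\alpha}$ for $1\le\alpha\le M_n$, define
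\[
2\pi z_n(x)=\sum_{k=1}^L\theta_n(x-\xi_k)-\sum_{l,\beta}\Theta_{nl}(x-x_{l\beta})-2n\psi .
\]
The \emph{Gaudin--Takahashi equations} are
\begin{equation}\label{eq:GT}
z_n(x_{n\alpha})=I_{n\alpha},\qquad I_{n\alpha}\in\Z+\tfrac12(L+M_n+1).
\end{equation}
The centres are only defined modulo $\pi$. Adding $\pi$ to $x_{l\beta}$ increases $I_{n\alpha}$ by
\[
A_{n\alpha,l\beta}=\delta_{nl}\delta_{\alpha\beta}(P_n+M_n)+2\min(n,l)-\delta_{nl}.
\]

\begin{definition}\label{def:label}
A \emph{label} consists of a content $(M_n)$ with $\sum_n nM_n=N$, together with quantum numbers $I_{n\alpha}\in\Z+\frac12(L+M_n+1)$ that are distinct modulo $P_n+M_n$ for each $n$. The vector $I$ is taken up to integer combinations of the columns of $A$, and up to permutations of the index $\alpha$ for each $n$.
\end{definition}

The rest of the paper is organized as follows.
\begin{itemize}
\item In Section~\ref{sec:two}, we look at two particles and explain why the usual argument for strings does not extend to positive density.
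\item In Section~\ref{sec:setup}, we introduce the functions $T_n$ and prove that they are exponentially small near the real axis.
\item In Section~\ref{sec:strings}, we read off the string centres from the zeros of the $T_n$ and prove Theorem~\ref{thm:strings}.
\item In Section~\ref{sec:count}, we define the quantum numbers, deform to large anisotropy and prove Theorem~\ref{thm:count}.
\item In Section~\ref{sec:xxx}, we localize the argument and prove Theorem~\ref{thm:xxx}.
\item In Appendix~\ref{app}, we record the facts from potential theory that we use.
\end{itemize}

\section{The two-particle case}\label{sec:two}

This section is an illustration and is not used in the proofs. We take $\xi_k=\psi=0$.

\subsection{Direct approach}

Suppose that $N=2$ and that the roots are $x\pm iy$ with $y>0$ and $y\ne\eta/2$. Taking absolute values in~\eqref{eq:BE} gives
\[
\frac{\sinh(2y+\eta)}{|\sinh(2y-\eta)|}=\left|\frac{\sin(x+iy+i\eta/2)}{\sin(x+iy-i\eta/2)}\right|^L\ge\left(\frac{\cosh(y+\eta/2)}{\cosh(y-\eta/2)}\right)^L\ge e^{cL\min(y,1)}.
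\]
The left side is at most $e^{Cy}$ for $y\le\eta/4$. So for large $L$ we have $y>\eta/4$, and then $|2y-\eta|\le Ce^{-cL}$. Thus the roots are either real or form a 2-string. According to~\eqref{eq:count}, there are $L(L-3)/2$ states of the first kind and $L$ of the second, for a total of $\binom L2$.

\subsection{Fused transfer matrices}

When $N$ is proportional to $L$, the products in~\eqref{eq:BE} have exponential size themselves. They may then balance the ratio of the values of $\phi$ without any single factor being small, and the direct approach gives nothing.

We therefore look for the centres before the roots. For one exact $l$-string centred at $0$, cancellation gives
\begin{equation}\label{eq:ideal}
\frac{Q^{[-n]}(u)}{Q^{[n]}(u)}=\prod_{k=|n-l|+1,\,|n-l|+3,\,\dots,\,n+l-1}\frac{\sin(u-ik\eta/2)}{\sin(u+ik\eta/2)} .
\end{equation}
This ratio has a zero at height $\eta/2$ exactly when $l=n$. It is also the first term in the expansion of $T_n^{[1]}/\phi^{[n+1]}$, where $T_n$ is the entire function defined in~\eqref{eq:Tn}. So the centres of the $n$-strings should appear as zeros of $T_n$ at height $\eta$. Since the $T_n$ have no poles, the maximum principle applies to them before anything is known about the roots.

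\section{The analytic set-up}\label{sec:setup}

Until Section~\ref{sec:xxx} we assume that $\Delta>1$ and $m>0$. We write $u=x+iy$.

\subsection{The roots of an arbitrary eigenstate}

Call a solution of~\eqref{eq:BE} \emph{admissible} if, modulo $\pi$, the $\lambda_j$ are distinct, no two differ by $i\eta$, and none equals $\xi_k\pm i\eta/2$. We use the following form of generic completeness.

\begin{theorem}[Tarasov--Varchenko~\cite{TV}]\label{thm:TV}
Fix $\eta>0$. For generic inhomogeneities and generic twist, the Bethe equations have exactly $\binom LN$ admissible solutions up to order. Their Bethe vectors form a basis of the $N$-particle space and are eigenvectors of $\bT(u)$, with eigenvalues given by~\eqref{eq:TQ}.
\end{theorem}

In particular this applies to a dense set of real $(\xi,\psi)$. Put $w=\phi/(Q^{[1]}Q^{[-1]})$ and define
\begin{equation}\label{eq:Tn}
T_n=Q^{[n+1]}Q^{[-n-1]}\big(w^{[n]}+w^{[n-2]}+\dots+w^{[-n]}\big).
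\end{equation}
Thus $T_{-1}=0$, $T_0=\phi$ and $T_1=T$. Let $\mathcal P_d$ be the span of $e^{-idu},e^{-i(d-2)u},\dots,e^{idu}$.

\begin{proposition}\label{prop:roots}
For all $\eta>0$ and real $(\xi,\psi)$, every eigenstate has a unique multiset of Bethe roots. It is invariant under complex conjugation, and depends continuously on the parameters and the eigenvalue. Each $T_n$ belongs to $\mathcal P_L$ and is real on $\R$.
\end{proposition}

\begin{proof}
Approximate the parameters by generic real ones. Along a subsequence, orthonormal eigenbases converge to an orthonormal eigenbasis, so each eigenvalue $T$ is a limit of eigenvalues satisfying~\eqref{eq:TQ}. After normalization, the corresponding elements $e^{\psi u/\eta}Q$ of $\mathcal P_N$ have a non-zero limit point, which gives a solution of~\eqref{eq:TQ}.

Let $e^{iN'u}$ be the highest term of this limit point. Letting $y\to-\infty$ in~\eqref{eq:TQ}, we find that the ratio of the coefficients of $e^{iLu}$ in $T$ and $\phi$ has squared modulus
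\[
4\cos^2\psi+4\sinh^2\big(\eta(L-2N')/2\big).
\]
By continuity the same formula holds with $N$ in place of $N'$. Since $L-2N'\ge L-2N>0$, we get $N'=N$. The lowest term is treated in the same way, so the limit has $N$ roots in $\C/\pi\Z$.

If $Q_1$ and $Q_2$ are two such solutions, then~\eqref{eq:TQ} shows that $(Q_1^{[1]}Q_2^{[-1]}-Q_1^{[-1]}Q_2^{[1]})/\phi$ has period $i\eta$. It tends to zero as $y\to\infty$, so it vanishes. Then $Q_1/Q_2$ is a rational function of $e^{2iu}$ with period $i\eta$, and hence is constant. Uniqueness and the compactness argument above give continuity. Since $T$ and $\phi$ are real, uniqueness also gives invariance under conjugation. So we may take $Q$ real on $\R$, and then so is $T_n$.

For an admissible solution, $w$ has simple poles at $\lambda_j\pm i\eta/2$, and the two residues are opposite by~\eqref{eq:BE}. These poles cancel in the sum in~\eqref{eq:Tn}, except at its two ends, where the prefactor removes them. So $T_n$ is entire, and its growth and periodicity show that $T_n\in\mathcal P_L$. This property passes to the limit.
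\end{proof}

\subsection{Functional relations}\label{sec:relations}

The following identities are standard~\cite{KR,KP,KLWZ}.

\begin{lemma}
For $n\ge0$ we have
\begin{align}
T_n^{[1]}T_n^{[-1]}&=\phi^{[n+1]}\phi^{[-n-1]}+T_{n-1}T_{n+1},\label{eq:Tsys}\\
T_{n+1}^{[1]}Q^{[n+1]}&=\phi^{[n+2]}Q^{[-n-1]}+T_nQ^{[n+3]},\label{eq:B1}\\
T_{n+1}^{[1]}Q^{[1-n]}&=T_n^{[2]}Q^{[-n-1]}+\phi^{[-n]}Q^{[n+3]}.\label{eq:B2}
\end{align}
\end{lemma}

\begin{proof}
The first is the identity $(a+b)(b+d)=ad+b(a+b+d)$ with $a=w^{[n+1]}$, $b=w^{[n-1]}+\dots+w^{[1-n]}$ and $d=w^{[-n-1]}$. The other two follow by splitting off the first or the last term of the sum defining $T_{n+1}^{[1]}$.
\end{proof}

Put $Y_n=T_{n-1}T_{n+1}/(\phi^{[n+1]}\phi^{[-n-1]})$, so that $Y_0=0$. Then~\eqref{eq:Tsys} gives
\begin{equation}\label{eq:Ysys}
1+Y_n=\frac{T_n^{[1]}T_n^{[-1]}}{\phi^{[n+1]}\phi^{[-n-1]}}\quad(n\ge0),\qquad Y_n^{[1]}Y_n^{[-1]}=(1+Y_{n-1})(1+Y_{n+1})\quad(n\ge1).
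\end{equation}

Let $S$ be the strip $|y|\le\eta/2$. For $n\ge0$, let $W_n>0$ be the function on $S$ whose logarithm is the Poisson integral of the boundary values
\[
\log W_n(x\pm i\eta/2)=\log|\phi^{[n+1]}(x)|.
\]
For $n\ge1$ we have
\begin{equation}\label{eq:WW}
W_{n-1}W_{n+1}=|\phi^{[n+1]}\phi^{[-n-1]}|\qquad\text{on } S,
\end{equation}
since both sides have harmonic logarithms and the same boundary values. We work with the three functions
\[
\tau_n=\frac{|T_n|}{W_n},\qquad g_n=\frac{W_n\,|T_n^{[2]}|}{|\phi^{[n+2]}\phi^{[-n]}|},\qquad r_n=\frac{W_n\,|Q^{[n+3]}|}{|\phi^{[n+2]}Q^{[-n-1]}|}.
\]
We set $r_n=\infty$ at the zeros of $Q^{[-n-1]}$. By~\eqref{eq:Ysys}, \eqref{eq:WW} and the reality of $T_n$,
\begin{equation}\label{eq:tau}
|Y_n|=\tau_{n-1}\tau_{n+1},\qquad \tau_n(x\pm i\eta/2)^2=1+Y_n(x),\qquad |1+Y_n^{[1]}|=\tau_ng_n .
\end{equation}

The function $\log\tau_n$ is subharmonic. So $\mu_n=\sup_S\tau_n$ is also the supremum of $\tau_n$ on the boundary of $S$, and $\mu_0=1$. We put $\tau_{-1}=\mu_{-1}=0$. A shift of~\eqref{eq:B1} reads $T_nQ^{[n-1]}=\phi^{[n]}Q^{[-n-1]}+T_{n-1}^{[-1]}Q^{[n+1]}$. Since $|Q^{[k]}|=|Q^{[-k]}|$ on $\R$, it gives
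\begin{equation}\label{eq:real}
\tau_n\le(1+\mu_{n-1})\,\frac{|\phi^{[n]}|}{W_n}\cdot\frac{|Q^{[n+1]}|}{|Q^{[n-1]}|}\qquad\text{on }\R.
\end{equation}

The next lemma is the recursion that will produce strings.

\begin{lemma}\label{lem:descent}
Let $n\ge1$. Suppose that $r_n\le1$, $\tau_n\le1$ and $g_n\ge3$ at an interior point of $S$. Then at this point
\begin{equation}\label{eq:rouche}
\big|T_{n+1}^{[1]}Q^{[1-n]}-T_n^{[2]}Q^{[-n-1]}\big|<\big|T_n^{[2]}Q^{[-n-1]}\big|.
\end{equation}
In particular $Q^{[1-n]}\ne0$ there. If $n\ge2$, then also $r_{n-2}\le1$.
\end{lemma}

\begin{proof}
On the right of~\eqref{eq:B2}, the ratio of the second term to the first has modulus $r_n/g_n\le1/3$. This proves~\eqref{eq:rouche}. In~\eqref{eq:B1}, the corresponding ratio has modulus $\tau_nr_n$. Dividing~\eqref{eq:B1} by~\eqref{eq:B2} and using~\eqref{eq:WW}, we obtain
\[
r_{n-2}=\frac{W_{n-2}|Q^{[n+1]}|}{|\phi^{[n]}Q^{[1-n]}|}\le\frac{W_{n-2}|\phi^{[n+2]}|}{|\phi^{[n]}T_n^{[2]}|}\cdot\frac{1+\tau_nr_n}{1-r_n/g_n}=\frac{1+\tau_nr_n}{g_n-r_n}\le1.\qedhere
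\]
\end{proof}

\subsection{An a priori bound}

Fix $\eta_0>0$. Until the end of Section~\ref{sec:count} we assume $\eta\ge\eta_0$ and $m\ge m_0$, where $m_0$ is sufficiently large in terms of $\eta_0$. The positive constants $c$ and $C$ depend only on $\eta_0$ and may change from line to line.

Write $\langle f\rangle=\frac1\pi\int_0^\pi f(x)\,dx$. We repeatedly use Jensen's formula in the form
\begin{equation}\label{eq:jensen}
\big\langle\log|2\sin(\,\cdot+iy-\lambda)|\big\rangle=|y-\Im\lambda|.
\end{equation}
Let $S'$ be the strip $|y|\le3\eta/8$, and put $s_n=\max_{S'}\tau_n$. We now \emph{define} $P_n$ to be the number of zeros of $T_n$ in $S$, modulo $\pi$. We show in Lemma~\ref{lem:discs} that this agrees with~\eqref{eq:vacancy}.

\begin{proposition}\label{prop:apriori}
For every eigenstate and every $n\ge0$, the function $T_n$ has no zeros with $\eta/8\le|y|\le7\eta/8$, and
\[
s_n\le e^{-c\eta(m+P_n)}.
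\]
\end{proposition}

\begin{proof}
We first check that $\mu=\sup_n\mu_n$ is finite. Let $n\to\infty$ with the state fixed. Then $\log W_n=(n+1)L\eta/2+o(1)$. Since $\sum_j\Im\lambda_j=0$, we get
\begin{equation}\label{eq:tail}
r_n(x+iy)\longrightarrow e^{-m(\eta/2+y)}\qquad\text{uniformly on }S.
\end{equation}
Equation~\eqref{eq:B1} on the real axis gives $\mu_{n+1}\le1+\mu_n\max_\R r_n$ for large $n$. As $e^{-m\eta/2}<1$, the sequence $\mu_n$ is bounded.

The function $h_n=\log(\mu/\tau_n)$ is non-negative and superharmonic, unless $T_n$ vanishes identically, in which case~\eqref{eq:small} below is trivial. By~\eqref{eq:jensen},
\[
\langle\log|\phi^{[n]}|\rangle=\frac{nL\eta}2,\qquad\langle\log W_n\rangle=\frac{(n+1)L\eta}2,\qquad\big\langle\log|Q^{[n+1]}/Q^{[n-1]}|\big\rangle\le N\eta.
\]
Since $1+\mu_{n-1}\le2\mu$, averaging the logarithm of~\eqref{eq:real} gives
\begin{equation}\label{eq:mean}
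\langle h_n\rangle\ge\frac{m\eta}2-\log2\ge\frac{m\eta}4 .
\end{equation}
Corollary~\ref{cor:harnack} turns this into the pointwise bound
\begin{equation}\label{eq:small}
\tau_n\le\mu\,e^{-c\eta m}\qquad\text{on }S'.
\end{equation}
By the first two identities in~\eqref{eq:tau}, we now have $\mu_n^2\le1+\mu^2e^{-2c\eta m}$ for all $n$. Taking the supremum over $n$ gives $\mu\le2$.

It follows that $s_n\le1/2$ and $|Y_n|\le1/4$ on $S'$. By~\eqref{eq:Ysys}, the functions $T_n^{[\pm1]}$ have no zeros in $S'$, which is the first assertion.

Finally, compare the mean of $h_n$ on $\R$ with the average of its means on the two boundary lines of $S$. By~\eqref{eq:jensen}, the difference is the sum of $\eta/2-|\Im v|$ over the zeros $v$ of $T_n$ in $S$. So $\langle h_n\rangle\ge3\eta P_n/8$. Together with~\eqref{eq:mean}, this gives $\langle h_n\rangle\ge\eta(m+P_n)/8$, and a second application of Corollary~\ref{cor:harnack} finishes the proof.
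\end{proof}

\section{Proof of Theorem~\ref{thm:strings}}\label{sec:strings}

\subsection{Holes and centres}

Let $n\ge1$. By Proposition~\ref{prop:apriori}, the function $Y_n^{[1]}$ has neither zeros nor poles in $S'$. So we may write
\[
Y_n^{[1]}=e^{-iZ_n},
\]
with $Z_n$ holomorphic on $S'$. Put $K_n=(P_{n-1}+P_{n+1})/2$.

\begin{lemma}\label{lem:Z}
The number $K_n$ is a positive integer, and $Z_n(u+\pi)=Z_n(u)+2\pi K_n$. There is $\delta>0$, depending only on $\eta_0$, such that
\begin{enumerate}
\item[(a)] $|\Im Z_n|\le Cs_n$ on $\R$;
\item[(b)] $\Re Z_n'\ge cK_n$ for $|y|\le\delta$;
\item[(c)] $\pm\Im Z_n\ge c$ for $\delta\le\pm y\le3\eta/8$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U=\Im Z_n=\log|Y_n^{[1]}|$, and let $U_e$ and $U_o$ be its even and odd parts in $y$. By reality and~\eqref{eq:Ysys},
\begin{equation}\label{eq:even}
2U_e=\log|1+Y_{n-1}|+\log|1+Y_{n+1}|.
\end{equation}
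On $S'$ we have $|Y_{n\pm1}|\le s_n/2\le1/4$ by~\eqref{eq:tau}. So $|U_e|\le Cs_n$, which proves (a), and also $U_e\ge\log(3/4)$. On the line $y=-3\eta/8$ we have $U=\log|Y_n(x+i\eta/8)|\le\log(1/4)$. Hence $U_o\ge\log3$ on the line $y=3\eta/8$. Since $U_o$ is harmonic, periodic and zero on $\R$, it is positive for $0<y\le3\eta/8$.

The mean of $\log|Y_n|$ on a horizontal line is an even function of the height. By~\eqref{eq:jensen}, its slope increases by $2$ at each zero of $Y_n$. So the slope is $P_{n-1}+P_{n+1}$ at heights between $\eta/8$ and $7\eta/8$, and the mean of $U_o$ at height $y$ is $2K_ny$. Thus $K_n>0$. The Cauchy--Riemann equations give $Z_n(u+\pi)=Z_n(u)+2\pi K_n$, and $K_n$ is an integer because $Y_n$ has period $\pi$.

By Harnack's inequality, $cK_n\le U_o\le CK_n$ on the line $y=\eta_0/4$. The maximum principle then gives
\[
cK_ny\le U_o\le CK_ny\qquad\text{for }0\le y\le\eta_0/4.
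\]
In particular $\Re Z_n'=\partial_yU_o\ge cK_n$ on $\R$. Since $|U|\le CK_n$ for $|y|\le\eta_0/4$, we also have $|Z_n''|\le CK_n$ for $|y|\le\eta_0/8$. This proves (b) for small $\delta$. Finally, $U_o\ge c$ on the lines $y=\delta$ and $y=3\eta/8$, and hence between them. As $|U_e|\le Cs_n$ is small when $m_0$ is large, we obtain (c).
\end{proof}

By (b), we have
\begin{equation}\label{eq:lip}
|Z_n(u)-Z_n(u')|\ge cK_n|u-u'|\qquad\text{in the strip }|y|\le\delta.
\end{equation}
By (c) and the argument principle on a long rectangle, $Z_n$ takes every real value in this strip, and it takes no real value elsewhere in $S'$. So for each odd multiple $\omega$ of $\pi$ there is a unique $v_\omega\in S'$ with $Z_n(v_\omega)=\omega$. There is also a unique $x_\omega\in\R$ with $\Re Z_n(x_\omega)=\omega$.

The points $v_\omega$ are the zeros in $S'$ of
\[
1+Y_n^{[1]}=\frac{T_nT_n^{[2]}}{\phi^{[n+2]}\phi^{[-n]}}.
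\]
They are simple, and there are $K_n$ of them modulo $\pi$. Each is either a zero of $T_n$, which one thinks of as a hole, or a zero of $T_n^{[2]}$.

\begin{definition}
We call $x_\omega$ an \emph{$n$-centre} if $v_\omega$ is a zero of $T_n^{[2]}$. We let $M_n$ be the number of $n$-centres modulo $\pi$.
\end{definition}

Thus $K_n=P_n+M_n$.

\begin{lemma}\label{lem:discs}
Only finitely many $M_n$ are non-zero, and~\eqref{eq:vacancy} holds. One can choose an open disc about each centre $x_\omega$, containing $v_\omega$, such that $g_n\ge3$ for all $n\ge1$ at the points of $S'$ outside these discs. Modulo $\pi$, the sum of all the radii is at most $e^{-c\eta m}$.
\end{lemma}

\begin{proof}
The two expressions for $K_n$ give
\[
P_{n-1}-2P_n+P_{n+1}=2M_n\ge0.
\]
Also $0\le P_n\le L=P_0$, because $T_n\in\mathcal P_L$. A bounded convex sequence of integers is eventually constant. So only finitely many $M_n$ are non-zero, and $P_n-P_{n+1}=2\sum_{l>n}M_l$. This gives~\eqref{eq:vacancy}. It also shows that the integers $P_n$ are distinct as $n$ ranges over the indices with $M_n>0$.

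Let $G$ be a component of the set $\{g_n<3\}$ in $S'$. By~\eqref{eq:tau}, we have $|1+e^{-iZ_n}|\le3s_n$ on $G$. So $Z_n(G)$ lies within $Cs_n$ of a single odd multiple $\omega$ of $\pi$. By Lemma~\ref{lem:Z} and~\eqref{eq:lip}, the set $G$ lies in the open disc of radius $Cs_n/K_n$ about $x_\omega$. In particular $g_n=3$ on $\partial G$.

The function $\log g_n$ is harmonic away from the zeros of $T_n^{[2]}$. By the minimum principle, $G$ contains such a zero, which can only be $v_\omega$. Hence $x_\omega$ is an $n$-centre. Conversely, every zero of $T_n^{[2]}$ in $S'$ lies in such a component. We therefore take the discs of radius $Cs_n/K_n$ about the $n$-centres. Since $M_n\le K_n$, Proposition~\ref{prop:apriori} bounds the sum of their radii by
\[
C\sum_{n:\,M_n>0}s_n\le Ce^{-c\eta m}\sum_{P\ge0}e^{-c\eta P}\le Ce^{-c\eta m}.
\]
The constant $C$ is absorbed by decreasing $c$ and increasing $m_0$.
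\end{proof}

\subsection{From centres to strings}\label{sec:assemble}

Let $D$ be the union of the discs of Lemma~\ref{lem:discs}. By~\eqref{eq:tail}, we have $r_n\le1$ on $S'$ for all large $n$. Lemma~\ref{lem:descent} and downward induction give
\begin{equation}\label{eq:outside}
r_n\le1\quad\text{and}\quad Q^{[-n]}\ne0\qquad\text{on }S'\setminus D,\text{ for all }n\ge0 .
\end{equation}
Moreover,~\eqref{eq:rouche} holds on $S'\setminus D$ for all $n\ge1$.

The set $D$ and the multiset of roots are both invariant under conjugation, and the translates $S'+ij\eta/2$ with $j\in\Z$ cover the plane. So~\eqref{eq:outside} shows that every Bethe root lies in one of the disjoint sets $D+ij\eta/2$.

Fix a component $\Omega$ of $D$. It is invariant under conjugation and has diameter at most $2e^{-c\eta m}$. Let $M_n(\Omega)$ be the number of $n$-centres in $\Omega$, which is also the number of zeros of $T_n^{[2]}$ in $\Omega$. Let $N_j(\Omega)=N_{-j}(\Omega)$ be the number of Bethe roots in $\Omega+ij\eta/2$. Since $T_{n+1}^{[1]}$ has no zeros in $S'$, Rouch\'e's theorem and~\eqref{eq:rouche} give
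\begin{equation}\label{eq:step}
N_{n-1}(\Omega)=M_n(\Omega)+N_{n+1}(\Omega)\qquad\text{for }n\ge1 .
\end{equation}
As $N_j(\Omega)=0$ for large $j$, we conclude that
\[
N_j(\Omega)=M_{|j|+1}(\Omega)+M_{|j|+3}(\Omega)+\cdots .
\]

The right side is the number of points at height $j\eta/2$ that one obtains by placing an exact $n$-string at each $n$-centre in $\Omega$. So the roots in the translates of $\Omega$ can be matched with the points of these exact strings, each root being within $\operatorname{diam}\Omega$ of its partner. This proves Theorem~\ref{thm:strings}, with deviation at most $e^{-c\eta m}$ uniformly for $\eta\ge\eta_0$ and real $(\xi,\psi)$. The content of the state is $(M_n)$. \qed

\section{Proof of Theorem~\ref{thm:count}}\label{sec:count}

\subsection{Quantum numbers}

Let $\eps=e^{-c\eta m}$ bound the deviations and all the $s_n$. Choose real representatives $x_{n\alpha}$ of the centres, and use them to define the functions $z_n$.

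\begin{proposition}\label{prop:label}
If $L\eps$ is sufficiently small in terms of $\eta_0$, then $z_n(x_{n\alpha})=I_{n\alpha}+O(L\eps)$, where $(M_n)$ and $(I_{n\alpha})$ form a label. This label does not depend on the choice or numbering of the representatives.
\end{proposition}

\begin{proof}
Let $\widetilde Q$ be obtained from $Q$ by replacing each string with the exact string at its centre. Put $t_n=T_n^{[1]}/\phi^{[n+1]}$. On the lines $y=\pm\eta/4$, equations~\eqref{eq:B1} and~\eqref{eq:outside} give
\begin{equation}\label{eq:t}
t_n=\frac{Q^{[-n]}}{Q^{[n]}}\big(1+O(\eps)\big)=\frac{\widetilde Q^{[-n]}}{\widetilde Q^{[n]}}\big(1+O(L\eps)\big).
\end{equation}
Here we used that the zeros of $Q^{[\pm n]}$ are at distance at least $\eta/8$ from these lines. By~\eqref{eq:ideal}, the ratio $\widetilde Q^{[-n]}/\widetilde Q^{[n]}$ has neither zeros nor poles between the two lines. By the maximum principle, the last expression for $t_n$ in~\eqref{eq:t} therefore holds on $\R$ as well.

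Now $Y_n^{[1]}=t_{n-1}t_{n+1}\phi^{[n]}/\phi^{[-n]}$. Substituting~\eqref{eq:ideal} for each string, we find
\[
e^{-iZ_n(x)}=(-1)^{L+M_n}e^{-2\pi iz_n(x)}\big(1+O(L\eps)\big)\qquad\text{for }x\in\R.
\]
By continuity, $\Re Z_n=2\pi z_n+\pi(L+M_n)+2\pi k+O(L\eps)$ for an integer $k$ independent of $x$. At the $n$-centres, the values of $\Re Z_n$ are odd multiples of $\pi$ that are distinct modulo $2\pi K_n=2\pi(P_n+M_n)$. This gives the first assertion. The second follows from the definition of the matrix $A$.
\end{proof}

\begin{lemma}\label{lem:constant}
Fix $L$ and $N$. The number of eigenstates with a given content is the same for all $\eta\ge\eta_0$ and all real $(\xi,\psi)$. The number of eigenstates with a given label is the same throughout the range of parameters in which Proposition~\ref{prop:label} applies.
\end{lemma}

\begin{proof}
Both sets of parameters are connected, so it suffices to prove local constancy. Take a convergent sequence of parameters, and pass to a subsequence along which the orthonormal eigenbases converge. For each basis vector, the functions $T_n$ converge by Proposition~\ref{prop:roots}. The zeros of $T_n^{[2]}$ in $S'$ stay away from the boundary of $S'$. So by Hurwitz's theorem $M_1,\dots,M_N$ are eventually equal to their values at the limit. By Lemma~\ref{lem:Z}(b) the centres converge, and hence so do the numbers $z_n(x_{n\alpha})$. Since the errors $O(L\eps)$ are less than $1/4$, the quantum numbers are eventually equal to those at the limit.
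\end{proof}

\subsection{The enumeration of labels}

The next computation is essentially that of~\cite{KN,KTT}.

\begin{lemma}\label{lem:A}
Fix a content with $\sum_n nM_n=N$. The matrix $A$ is invertible, and the number of labels with this content is~\eqref{eq:count}. The solution of the equations $(Ab)_{n\alpha}=n$ has entries that depend only on $n$, are positive, and increase strictly with $n$.
\end{lemma}

\begin{proof}
Let $n_1<\dots<n_s$ be the lengths that occur, and put $n_0=0$, $d_j=n_j-n_{j-1}$ and $p_j=P_{n_j}$. Then $p_0=L$, $p_s=m$, and $p_{j-1}-p_j=2d_j\sum_{l\ge j}M_{n_l}$.

On vectors supported on one length $n$ and having sum zero, $A$ acts as the scalar $K_n=P_n+M_n$. On vectors that take a single value $b_j$ on each length $n_j$, it acts by
\[
(Fb)_j=p_jb_j+2\sum_l\min(n_j,n_l)M_{n_l}b_l .
\]
Put $b_0=(Fb)_0=0$ and $e_j=b_j-b_{j-1}$. Then
\[
(Fb)_j-(Fb)_{j-1}=p_{j-1}e_j+d_j\sum_{k>j}\frac{p_{k-1}-p_k}{d_k}\,e_k .
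\]
This system is triangular, so $\det F=p_0p_1\cdots p_{s-1}$. For $e_k=md_k/(p_{k-1}p_k)>0$, the right side telescopes to $d_j$. This proves the last assertion.

Modulo the columns of $A$, there are $\det A=\det F\prod_jK_{n_j}^{M_{n_j}-1}$ vectors of quantum numbers. Adding a column of $A$ does not change the differences $I_{n\alpha}-I_{n\beta}$ modulo $K_n$. So the proportion of classes that satisfy the distinctness condition is $\prod_n M_n!\binom{K_n}{M_n}K_n^{-M_n}$. For such a class, the entries of $A^{-1}I$ belonging to one length are distinct modulo $1$, so the permutations act freely. The number of labels is therefore
\[
p_0\cdots p_{s-1}\prod_{j=1}^s\frac1{K_{n_j}}\binom{K_{n_j}}{M_{n_j}}=p_0\cdots p_{s-1}\prod_{j=1}^s\frac1{p_j}\binom{K_{n_j}-1}{M_{n_j}},
\]
which is~\eqref{eq:count}.
\end{proof}

\subsection{The count at large anisotropy}

In view of Lemmas~\ref{lem:constant} and~\ref{lem:A}, it remains to find one choice of parameters, with $L\eps$ small, at which every label occurs exactly once. We keep $L$ and $N$ fixed and let $\eta\to\infty$. Then $\eps\to0$, and $\theta_k(x)-2x\to0$ uniformly on $\R$ for $k\ge1$. For $\xi=0$ and $\psi=\psi_0$, the equations~\eqref{eq:GT} become the linear system
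\begin{equation}\label{eq:linear}
(Ax^0)_{n\alpha}=\pi I_{n\alpha}+n\psi_0 .
\end{equation}

For any label, the $x^0_{n\alpha}$ with the same $n$ are distinct modulo $\pi$. By Lemma~\ref{lem:A}, entries belonging to different lengths move at different non-zero speeds as $\psi_0$ varies. We may thus fix $\psi_0$ so that, for each of the finitely many labels, all the $x^0_{n\alpha}$ are distinct and non-zero modulo $\pi$. Now choose a sequence of real parameters $(\eta,\xi,\psi)\to(\infty,0,\psi_0)$ to which Theorem~\ref{thm:TV} applies.

\begin{proposition}\label{prop:large}
Far enough along this sequence, every label belongs to exactly one eigenstate.
\end{proposition}

\begin{proof}
Fix a label and a representative $I$. For each string $a=(n,\alpha)$, introduce unknowns $\nu_{aj}$ by
\[
\lambda_{aj}=\nu_{aj}+i\eta h_{aj},\qquad h_{aj}=\tfrac12(n+1-2j),\qquad j=1,\dots,n .
\]
We let $\nu$ range over a small fixed polydisc about the point $\nu_{aj}=x^0_a$.

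Multiply the Bethe equations over the set $J=\{\lambda_{a1},\dots,\lambda_{ak}\}$. The factors belonging to pairs inside $J$ cancel, and we obtain
\[
G_{ak}:=e^{-2ik\psi}\prod_{\lambda\in J}\left[\frac{\phi(\lambda-i\eta/2)}{\phi(\lambda+i\eta/2)}\prod_{\lambda'\notin J}\frac{\sin(\lambda-\lambda'+i\eta)}{\sin(\lambda-\lambda'-i\eta)}\right]=1 .
\]
For admissible points, the equations $G_{ak}=1$ for all $a$ and $k$ are equivalent to~\eqref{eq:BE}.

Each factor of $G_{ak}$ has the form $\sin(d+i\eta h)$, where $h$ is constant and $d$ is a difference of two of the variables $\nu_{bj}$, $\xi_l$. After division by $e^{\eta|h|}$, it converges uniformly on the polydisc. The limit has no zeros if $h\ne0$. By the choice of $\psi_0$, it also has no zeros if $h=0$, with one exception: the factor $\sin(\nu_{ak}-\nu_{a,k+1})$ in the denominator when $k<n$.

The total power of $e^\eta$ in $G_{ak}$ is $\sum_{j\le k}\chi(h_{aj})$, where
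\[
\chi(h)=L\big(|h-\tfrac12|-|h+\tfrac12|\big)+\sum_{b,j}\big(|h-h_{bj}+1|-|h-h_{bj}-1|\big).
\]
The function $\chi$ is odd, and $\chi(h)\le-L+2N=-m$ for $h\ge1/2$. So this power is at most $-m$ for $k<n$, and is zero for $k=n$.

For $k<n$, the equation $G_{ak}=1$ therefore reads
\[
\sin(\nu_{ak}-\nu_{a,k+1})=\widetilde G_{ak}(\nu),
\]
where $\widetilde G_{ak}$ is holomorphic, has no zeros, and tends to $0$ uniformly. The function $G_{an}$ is holomorphic and converges uniformly. On exact strings with real centres $x_b$ it equals $e^{2\pi i(z_n(x_a)-I_a)}$, so its limit on exact strings is $e^{2i(A(x-x^0))_a}$.

Since $A$ is invertible, the limiting system has a non-degenerate solution at the centre of the polydisc. Suppose that the polydisc is small enough and $\eta$ is large. By the inverse function theorem, the system then has exactly one solution in the polydisc, and this solution tends to the centre. It is admissible because $\widetilde G_{ak}\ne0$, so by Theorem~\ref{thm:TV} it belongs to exactly one eigenstate. A union of exact strings determines their lengths and centres. So the centres of this eigenstate tend to $x^0$, and by~\eqref{eq:linear} its label is the given one.

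Conversely, take an eigenstate with the given label, and choose representatives of its centres with quantum numbers $I$. By Proposition~\ref{prop:label} and~\eqref{eq:linear}, the centres tend to $x^0$. The deviations tend to zero, so the roots lie in the polydisc. They are admissible by Theorem~\ref{thm:TV}, and hence coincide with the solution just found.
\end{proof}

Take $\eta_0$ with $\cosh\eta_0=\Delta$. Part (a) of Theorem~\ref{thm:count} follows from Proposition~\ref{prop:large} and Lemmas~\ref{lem:constant} and~\ref{lem:A}. If $m\ge C\log L$ with $C$ large, then Proposition~\ref{prop:label} applies for all $\eta\ge\eta_0$, with error at most $e^{-cm}$ after decreasing $c$. Part (b) then follows from Proposition~\ref{prop:large} and Lemma~\ref{lem:constant}. \qed

\section{The isotropic point}\label{sec:xxx}

We now take $\Delta=1$, and set $\eta=1$, $\phi(u)=u^L$ and $Q(u)=\prod_j(u-\lambda_j)$. Let
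\[
\bT_n(u)=\operatorname{Tr}\big[(u+i\vec S\cdot\vec\sigma_L)\cdots(u+i\vec S\cdot\vec\sigma_1)\big],
\]
where $\vec S$ is the spin operator of an auxiliary space of dimension $n+1$. We use two known facts.
\begin{itemize}
\item Each joint eigenvalue $T$ of the operators $\bT_1(u)$ on the states of total spin $L/2-N$ satisfies~\eqref{eq:TQ} for a unique monic polynomial $Q$ of degree $N$~\cite{MTV}. The zeros of $Q$ are the Bethe roots.
\item The $\bT_n(u)$ commute, and $\bT_1^{[n]}\bT_n^{[-1]}=\phi^{[n+1]}\bT_{n-1}^{[-2]}+\phi^{[n-1]}\bT_{n+1}$ for $n\ge1$~\cite{KRS,KR}.
\end{itemize}
As before, $T$ is real, and so $Q$ is real by uniqueness. The functions~\eqref{eq:Tn} satisfy the same recursion as the $\bT_n$. So they are the eigenvalues of the $\bT_n$, and are real polynomials of degree $L$.

The eigenvalues of $\vec S\cdot\vec\sigma$ are $n/2$ and $-n/2-1$. For $u=x+i/2$, each factor in $\bT_n(u)$ is therefore $|x+i(n+1)/2|$ times a unitary operator. Hence $\tau_n\le n+1$ on the boundary of $S$. All the functions involved have polynomial growth, so the Phragm\'en--Lindel\"of principle shows that Section~\ref{sec:relations} remains valid, with $\mu_n\le n+1$.

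Fix $0<\eps<1/2$ and $R\ge1$, and assume that $N\le(\frac12-\eps)L$. We use the rectangles
\[
B=\{|x|\le R+1,\ |y|\le\tfrac13\},\qquad B'=\{|x|\le R+3,\ |y|\le\tfrac38\}.
\]

\subsection{Centres in a window}

\begin{lemma}\label{lem:xxxcentres}
For each $n\ge0$ there is $c=c(n,\eps,R)>0$ such that, for all large $L$ and all eigenstates as above:
\begin{enumerate}
\item[(a)] $\tau_n\le e^{-cL}$ and $T_n^{[1]}\ne0$ on $B'$;
\item[(b)] if $n\ge1$, the zeros of $T_n^{[2]}$ in $B'$ with $|x|<R+2$ are simple, lie within $e^{-cL}$ of $\R$, and are at least $c_1/L$ apart, where $c_1$ is an absolute constant;
\item[(c)] if $n\ge1$, then $g_n\ge3$ on $B$ outside the open discs of radius $e^{-cL}$ about the real parts of these zeros.
\end{enumerate}
\end{lemma}

\begin{proof}
We integrate the logarithm of~\eqref{eq:real} over $[-X,X]$. For any $\lambda$, the integral of $\partial_y\log|u-\lambda|$ over a horizontal segment is at most $\pi$. So the ratio of the values of $Q$ contributes at most $\pi N$.

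On $\R$, the function $\log W_n$ is the convolution of $L\log|x+i(n+1)/2|$ with the even probability density $1/\cosh\pi x$. It follows that $\int_\R\log(|\phi^{[n]}|/W_n)\,dx=-\pi L/2$. We can therefore fix $X=X(n,\eps)$ such that, for large $L$,
\[
\int_{-X}^X\log\frac{n+1}{\tau_n}\,dx\ge\eps L .
\]
Lemma~\ref{lem:harnack} gives the bound on $\tau_n$. The non-vanishing of $T_n^{[1]}$ follows from~\eqref{eq:Ysys} and the bounds on $\tau_{n\pm1}$.

For $n\ge1$, define $Z_n$, $U$, $U_e$ and $U_o$ on $B'$ as in Lemma~\ref{lem:Z}. By~\eqref{eq:even}, we have $|U_e|\le e^{-cL}$. In the upper half of $B'$, the identity $U_o(u)=U_e(u)-U(\bar u)$ gives $U_o\ge cL$ on the top side, and $U_o\ge-1-\log(n(n+2))$ on the vertical sides. On the bottom side $U_o=0$. For $|x|\le R+2$, the harmonic measure of the top side is at least $cy$, and that of the vertical sides is at most $Cy$. Hence $U_o\ge cLy$ there, for large $L$.

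The rational function $Y_n^{[1]}$ has at most $4L$ zeros and poles, all outside $B'$. So $|Z_n'|$ and $|Z_n''|$ are at most $C_1L$ for $|x|\le R+2$ and $|y|\le1/3$, where $C_1$ is absolute. Thus $\Re Z_n'\ge cL$ on a rectangle $|x|\le R+2$, $|y|\le\delta$, with $\delta$ independent of $L$.

It follows that the zeros of $1+e^{-iZ_n}$ with $|x|<R+2$ are simple and exponentially close to $\R$. The values of $Z_n$ at two of them differ by at least $2\pi$, which proves (b). As in Lemma~\ref{lem:discs}, a component of $\{g_n<3\}$ that meets $B$ has exponentially small diameter, and contains a zero of $T_n^{[2]}$ by the minimum principle. This proves (c), after decreasing $c$.
\end{proof}

\subsection{Starting the recursion}

The limit~\eqref{eq:tail} is no longer available. Instead, we start the recursion at a height where there are few roots.

\begin{lemma}\label{lem:xxxtail}
For every $\delta>0$ there is $n_1=n_1(\delta,\eps,R)$ with the following property. For every eigenstate as above, one can find an integer $n$ with $2R+1<n\le n_1$, and at most $\delta L$ discs whose radii sum to at most $\delta$, such that $r_n\le1$ and $r_{n+1}\le1$ on $B$ outside these discs. Moreover, $Q^{[-n-1]}$ and $Q^{[-n-2]}$ each have at most $\delta L$ zeros in $B$.
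\end{lemma}

\begin{proof}
For $u\in B$, put $v=\bar u+i(n+1)/2$ and $b=1+2y\in[\frac13,\frac53]$. Then $|v-in/2|\le R+2$. Since $Q$ is real,
\[
\log r_n(u)=\log\frac{W_n(u)}{|\phi^{[n+2]}(u)|}+\sum_{j=1}^N\log\Big|1+\frac{ib}{v-\lambda_j}\Big| .
\]
We have $\log W_n=L\log\frac{n+1}2+O(L/n^2)$ on $B$. So the first term is $-bL/n+O(L/n^2)$. Here and below, implied constants depend on $\eps$ and $R$.

Call a root $\lambda$ \emph{$n$-close} if $|\lambda-in/2|<(1-\eps)n/2$. The roots that are not $n$-close contribute at most
\[
\frac{bN}{(1-\eps)n/2-R-2}\le(1-\eps)\frac{bL}n+O(L/n^2).
\]
Hence, for $n\ge n_0(\eps,R)$,
\begin{equation}\label{eq:close}
\log r_n(u)\le-\frac{\eps L}{4n}+\sum_{\lambda\ n\text{-close}}\log\Big|1+\frac{ib}{v-\lambda}\Big| .
\end{equation}

Let $\Sigma_n$ be the sum of $1/(1+|\lambda-in/2|)$ over the $n$-close roots. A root $\lambda$ can only be $n$-close if $|\lambda|<n<2|\lambda|/\eps$. So its total contribution to $\sum_{n\ge2}\Sigma_n/\log n$ is bounded in terms of $\eps$, and this series is $O(L)$. But $\sum1/(n\log n)$ diverges. So for any $\gamma>0$ there is $n_1$, independent of $L$ and the state, such that
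\[
\Sigma_n+\Sigma_{n+1}\le\gamma L/n\qquad\text{for some }n\in[n_0,n_1].
\]

The $n$-close roots with $|\lambda-in/2|>2R+4$ contribute at most $5\Sigma_n$ to~\eqref{eq:close}. If $n_0$ is large, every root with $|\lambda-in/2|\le2R+4$ is $n$-close, so there are at most $(2R+5)\Sigma_n$ of them. These account for all zeros of $Q^{[-n-1]}$ in $B$. By Lemma~\ref{lem:cartan}, they contribute at most $C(R,\delta)\Sigma_n$ to~\eqref{eq:close}, outside at most $(2R+5)\Sigma_n$ discs whose radii sum to at most $\delta/2$. The same holds with $n+1$ in place of $n$. The lemma follows on taking $\gamma$ small.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:xxx}}

Let $\delta>0$ be small, and take $n$ from Lemma~\ref{lem:xxxtail}. Call the closed discs of that lemma, together with their conjugates, \emph{exceptional}. Apply Lemma~\ref{lem:xxxcentres} to all indices up to $n_1+2$. Call the discs that it gives for the indices $1\le k\le n+1$ \emph{small}, and call their centres $k$-centres. There are at most $(n_1+1)L$ small discs, so the sum of their radii is exponentially small in $L$.

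By Lemma~\ref{lem:descent} and downward induction,~\eqref{eq:rouche} holds for all indices $1\le k\le n+1$ at the points of $B$ outside all these discs. So~\eqref{eq:step} holds for these indices whenever $\Omega\subset B$ is a domain, invariant under conjugation, whose boundary avoids the discs.

We first apply this to a rectangle $B_0=\{|x|<x_0,\ |y|<y_0\}$ with $R<x_0<R+1$ and $1/4<y_0<1/3$. For small $\delta$, we can choose $x_0$ and $y_0$ so that $\partial B_0$ avoids all the discs. For $0\le j\le n$ we obtain
\begin{equation}\label{eq:window}
0\le N_j(B_0)-\sum_{\substack{j<k\le n+1\\ k-j\text{ odd}}}M_k(B_0)\le\delta L .
\end{equation}
Each root lies in at most two of the sets $B_0+ij/2$. Summing the first inequality over $j$ therefore gives $\sum_{k\le n+1}kM_k(B_0)\le4N\le2L$.

Next, let $\Omega\subset B_0$ be a component of the union of the small discs whose closure meets no exceptional disc. Call the centres in such components \emph{good}. Since $r_n$ and $r_{n+1}$ are finite on $\Omega$, we have $N_{n+1}(\Omega)=N_{n+2}(\Omega)=0$. Exactly as in Section~\ref{sec:assemble}, the good $k$-centres are then the centres of disjoint $k$-strings of Bethe roots, with deviation at most $e^{-cL}$.

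A centre in $B_0$ that is not good is exponentially close to an exceptional disc. By Lemma~\ref{lem:xxxcentres}(b), a disc of radius $\rho$ accounts for at most $C(\rho L+1)$ such $k$-centres, with $C$ absolute. So for each $k$ there are at most $C\delta L$ of them. Also, for any $k_0$, there are at most $2L/k_0$ centres in $B_0$ with $k>k_0$.

By~\eqref{eq:window}, for each $|j|\le2R+1$ the number of roots in $B_0+ij/2$ that are not in our strings is at most
\[
\big(\delta+Ck_0\delta+2/k_0\big)L .
\]
These rectangles cover the disc $|\lambda|\le R$, and there are at most $4R+3$ of them. We choose $k_0$ large, and then $\delta$ small, so that the total is at most $\eps L$. \qed

\appendix

\section{On superharmonic functions}\label{app}

We use the following form of the weak Harnack inequality.

\begin{lemma}\label{lem:harnack}
Let $a,X>0$, and let $E$ be a compact subset of the strip $|y|<a$. There is $c>0$ such that every non-negative superharmonic function $h$ on this strip satisfies
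\[
\min_Eh\ge c\int_{-X}^Xh(x)\,dx .
\]
\end{lemma}

\begin{proof}
In the strip $0<y<a$, the function $h$ dominates the Poisson integral of its values on $[-X,X]$. The Poisson kernel is positive and continuous. So the inequality holds with $E$ replaced by the closed disc $E_0$ of radius $a/4$ about $ia/2$. In the rest of the strip $|y|<a$, the function $h$ dominates $\min_{E_0}h$ times the harmonic measure of $\partial E_0$. This harmonic measure is bounded below on $E\setminus E_0$.
\end{proof}

\begin{corollary}\label{cor:harnack}
For every $\eta_0>0$ there is $c>0$ with the following property. If $\eta\ge\eta_0$ and $h$ is non-negative, superharmonic and $\pi$-periodic on the strip $|y|<\eta/2$, then
\[
h(x+iy)\ge c\,\big(1-2|y|/\eta\big)\,\langle h\rangle .
\]
\end{corollary}

\begin{proof}
Lemma~\ref{lem:harnack} with $a=\eta_0/2$, $X=\pi$ and $E=[0,\pi]$ gives the inequality for $y=0$. The minimum principle extends it to each half of the strip, where the right side is harmonic.
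\end{proof}

We also use Cartan's classical estimate; see~\cite[Lecture 11]{Levin}.

\begin{lemma}\label{lem:cartan}
Given $\lambda_1,\dots,\lambda_K\in\C$ and $\rho>0$, there are at most $K$ discs, with radii summing to at most $2\rho$, outside which $\prod_{j=1}^K|v-\lambda_j|\ge(\rho/e)^K$.
\end{lemma}

\end{document}
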